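\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\pp}[1]{\langle #1^{\,n-1}\rangle}

\begin{document}

\title[Adjoint classes in families]
{Singular Hermitian metrics on adjoint classes: \\
Approximation in families and invariance of volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how singular Hermitian metrics with semi-positive curvature on adjoint classes behave under deformation. For families of compact K\"ahler manifolds of any dimension, we prove that the volume of $K_X+\beta$ is deformation invariant when $\beta$ is nef. This is the numerical form of Siu's conjecture on plurigenera. When $K_X+\beta$ is big, each of its positive currents is a limit of positive currents on the nearby fibers. The same method shows that the volume of the canonical bundle is constant in smooth projective families in positive and mixed characteristic, where the plurigenera themselves can jump.
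\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sec-1}

Adjoint bundles and their direct images are the main source of positively curved singular Hermitian metrics. Inayama and Matsumura \cite{IM24} approximated the canonical metric on $f_*\mathcal{O}(K_{\X/S}+L)$ by metrics that are smooth on Zariski open sets, and derived vanishing theorems from its Nakano positivity (see also \cite{IMW24}). Their construction uses a relatively ample bundle to absorb the loss of positivity in Demailly's approximation, and it discards the fibers at which base change fails. The behavior at such special fibers is the subject of the invariance of plurigenera. Siu \cite{Siu98, Siu02} proved it for complex projective families by $L^2$-extension, and conjectured it for K\"ahler families. This leads to three questions:
\begin{enumerate}
\item[(1)] Is the size of an adjoint class deformation invariant when no fiber is projective?
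\item[(2)] Can a singular metric on a special fiber be approximated from the nearby fibers?
\item[(3)] What survives when vanishing and extension theorems are false?
\end{enumerate}

We answer these questions at the level of volumes. Throughout the paper, a \textit{family} $f\colon \X\to S$ is a proper holomorphic submersion with connected fibers $X_t$ over a connected manifold. We also write $K_X$ for the first Chern class of the canonical bundle. The first two theorems address Question (1).

\begin{theo}\label{thm-main}
Let $f\colon\X\to S$ be a family whose fiber $X_0$ is K\"ahler. Let $\beta_t\in H^{1,1}(X_t,\R)$ converge to a nef class $\beta_0$ as $t\to0$. Then
\[
\lim_{t\to 0}\vol(K_{X_t}+\beta_t)=\vol(K_{X_0}+\beta_0).
\]
\end{theo}

\begin{theo}\label{thm-const}
Let $f\colon \X\to S$ be a family with $\X$ K\"ahler. Let $\beta$ be a closed real $(1,1)$-form on $\X$ whose class $\beta_t$ is nef on every fiber. Then $\vol(K_{X_t}+\beta_t)$ does not depend on $t$.
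\end{theo}

For line bundles on projective families, these statements follow from \cite{Siu98, Siu02, Nak04, Pau07}. Beyond the projective case, Levine \cite{Lev83} and Cao--P\u{a}un \cite{CP20} obtained extension results under conditions on pluricanonical forms, and Koll\'ar \cite{Kol21} treated central fibers that are projective and of general type. The closest work is that of Hacon--Li--Rao \cite{HLR26}, who studied volumes of adjoint classes for projective central fibers and for threefolds by the minimal model program. Our proof does not use that program.

The adjoint form of the class is essential. When $\mathbb{P}^1\times\mathbb{P}^1$ specializes to $\mathbb{F}_2$, the volume of one of the classes of bidegree $(1,2)$ and $(2,1)$ jumps from $4$ to $9/2$.

The next theorem answers Question (2). As usual, closed positive currents play the role of singular Hermitian metrics for transcendental classes.

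\begin{theo}\label{thm-approx}
In the situation of Theorem \ref{thm-main}, assume that $K_{X_0}+\beta_0$ is big. Then every closed positive current in $K_{X_0}+\beta_0$ is the weak limit, as $t\to0$, of closed positive currents in $K_{X_t}+\beta_t$.
\end{theo}

We turn to Question (3). In positive and mixed characteristic, the invariance of plurigenera is false \cite{KU85, Suh08}, even for all sufficiently divisible multiples \cite{Bri20, Kol23}. Volumes behave better.

\begin{theo}\label{thm-charp}
Let $\X$ be a flat projective scheme over a discrete valuation ring of any characteristic. Assume that the geometric generic fiber $X_\eta$ is smooth and connected, and that the geometric special fiber $X_0$ is integral. Let $Y\to X_0$ be a birational morphism from a smooth projective variety, and let $A$ be an $\R$-Cartier divisor on $\X$ that is nef on $X_0$. Then
\[
\vol(K_Y+A|_Y)\leq \vol(K_{X_\eta}+A|_{X_\eta}).
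\]
If $X_0$ is smooth and $Y=X_0$, then equality holds.
\end{theo}

In particular, being of general type and having a pseudo-effective canonical bundle are invariant in smooth projective families over any connected Noetherian base (Corollary \ref{cor-charp}). In residue characteristic zero, results of this kind are known from \cite{Nak04, Taka07}. In positive residue characteristic, to our knowledge, they were available only in low dimensions.

We do not prove Siu's conjecture for the individual plurigenera. The counterexamples above show that an argument valid in every characteristic cannot do so by itself.

We now explain the method. Let $\alpha_t$ be big classes, and let $P$ be the moving part of those currents (or sections) on $X_0$ that come from nearby fibers. The key inequality is
\begin{equation}\label{eq-idea}
K_{X_0}\cdot P^{n-1}\leq \lim_{t\to 0} K_{X_t}\cdot\pp{\alpha_t}.
\end{equation}
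For finitely generated linear series, it expresses the fact that the geometric genus of a curve section can only drop under specialization. In general, we consider currents on $X\times X$ with Lelong number at least $\e$ along the diagonal. The two sides of \eqref{eq-idea} govern the coefficient of $\e^{n+1}$ in the corresponding volumes, and volumes are upper semi-continuous. The main work is to control the error terms uniformly over all birational models. The diagonal was used earlier as a source of positivity by Ein--K\"uchle--Lazarsfeld \cite{EKL95} and Demailly--P\u{a}un \cite{DP04}.

\section{Definitions of volumes and preliminary results}\label{Sec-prelim}

This section collects the properties of volumes that we need, with attention to the uniformity of constants. Since the case of curves is classical, we assume $n=\dim X\geq2$. We work in two settings.
\begin{itemize}
\item[(K)] $X$ is a compact K\"ahler manifold. A \textit{model} is a smooth projective modification of $X$, and a \textit{class} is a real $(1,1)$-class on a model.
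\item[(P)] $X$ is a smooth projective variety over an uncountable algebraically closed field. A \textit{model} is a normal projective variety with a birational morphism to $X$, and a \textit{class} is the numerical class of an $\R$-Cartier divisor on a model. Here ``K\"ahler'' means ``ample''.
\end{itemize}
Pull-backs to higher models are omitted from the notation. We write $\xi\leq\xi'$ if $\xi'-\xi$ is pseudo-effective. We normalize $dd^c$ by $dd^c\log|z|^2=[z=0]$.

\begin{defi}[{\cite{Bou02}}]
In (K), the \textit{volume} of a class $\xi$ is the supremum of $\int T_{ac}^n$ over the closed positive currents $T\in\xi$, where $T_{ac}$ is the absolutely continuous part. It is zero if there is no such current. In (P), we use the usual volume of divisors.
\end{defi}

For the following facts, see \cite{Bou02, BEGZ10} in (K) and \cite{Laz04, Tak07, LM09, Cut15} in (P).

\begin{theo}\label{thm-known}
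{\rm (1)} The volume is continuous, monotone, and invariant under pull-back to models. It is positive exactly on big classes, and $\vol(Q)=Q^n$ for nef $Q$.

{\rm (2)} If $\xi$ is big, then $\vol(\xi)$ is the supremum of $Q^n$ over the decompositions $\xi=Q+D$ on models, with $Q$ K\"ahler and $D$ an effective $\R$-divisor.

{\rm (3)} Intersection numbers of nef classes are monotone for $\leq$. If $\xi$ is pseudo-effective and $Q$ is nef, then $\xi\cdot Q^{n-1}\geq\vol(\xi)^{1/n}(Q^n)^{1-1/n}$.

{\rm (4)} In {\rm (K)}, let $\mu$ be a smooth positive volume form of mass one. Every pseudo-effective class $\xi$ contains a positive current $T$ with $T_{ac}^n=\vol(\xi)\mu$ almost everywhere.

{\rm (5)} Let $T_j\to T$ be positive $(1,1)$-currents on a domain in $\mathbb{C}^n$. If $T_{j,ac}^n\geq\mu_j$ for continuous volume forms $\mu_j$ converging locally uniformly to $\mu$, then $T_{ac}^n\geq\mu$.
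\end{theo}

We also need the Morse inequality below. In (P) it is Siu's inequality \cite[Theorem 2.2.15]{Laz04}. In (K) it was conjectured in \cite{BDPP13} and proved for projective manifolds in \cite{WN19}. The K\"ahler case has been the subject of recent work, and we claim no priority for it; we include a proof for completeness. The proof refines the method of Chiose \cite{Chi16} and Popovici \cite{Pop16}, and uses a convex form of Lamari's duality \cite{Lam99} (cf.\,\cite{FLZZ26}).

\begin{prop}\label{prop-morse}
If $\alpha$ and $\beta$ are nef, then $\vol(\alpha-\beta)\geq\alpha^n-n\,\alpha^{n-1}\cdot\beta$.
\end{prop}

\begin{proof}
Denote the right-hand side by $d$. We may assume that $d>0$, that $\alpha$ is a K\"ahler class, and that $\beta$ is a K\"ahler form. We first show that
\begin{equation}\label{eq-gaud}
(\alpha-\beta)\cdot\chi^{n-1}\geq d^{1/n}\Big(\int\chi^n\Big)^{1-1/n}
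\end{equation}
for every Hermitian form $\chi$ with $dd^c\chi^{n-1}=0$. After scaling $\chi$, Yau's theorem gives a K\"ahler form $a\in\alpha$ with
\[
a^n=\chi^n+n\,\beta\wedge\chi^{n-1}.
\]
At a point, let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $a$ with respect to $\chi$, and let $b_i\geq0$ be the diagonal entries of $\beta$ in an orthonormal eigenbasis. Set $J:=\prod\lambda_i=1+\sum b_i$ and $x:=J/\lambda_n$. Then $\sum\lambda_i\geq J/x+(n-1)x^{1/(n-1)}$ and $J\sum b_i/\lambda_i\geq x(J-1)$. Hence
\begin{align*}
&\frac{n(a-\beta)\wedge\chi^{n-1}-(a^n-n\,a^{n-1}\wedge\beta)-(n-1)\chi^n}{\chi^n}\\
&\qquad\geq (J-1)\Big(x+\frac1x-2\Big)+\Big(\frac1x+(n-1)x^{1/(n-1)}-n\Big)\geq0.
\end{align*}
Integration and the arithmetic-geometric mean inequality give \eqref{eq-gaud}.

Fix a smooth positive volume form $\mu$ of mass $d$. Every strictly positive $(n-1,n-1)$-form can be written as $\Gamma=\chi^{n-1}$. On the open cone of such forms, the function
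\[
\mathcal{M}(\Gamma):=\int\mu^{1/n}(\chi^n)^{1-1/n}=\inf\Big\{\int\zeta\wedge\Gamma \ \Big|\ \zeta>0,\ \zeta^n=\mu\Big\}
\]
is concave and homogeneous of degree one. This cone meets $\ker dd^c$. On the intersection we have $(\alpha-\beta)\cdot\Gamma\geq\mathcal{M}(\Gamma)$, by \eqref{eq-gaud} and H\"older's inequality. By the Hahn--Banach theorem, the functional $\alpha-\beta$ on $\ker dd^c$ extends to a functional $T$ with $T\geq\mathcal{M}$ on the whole cone.

Thus $T$ is a positive current. It differs from a smooth representative of $\alpha-\beta$ by a current annihilating $\ker dd^c$, so it is closed and lies in $\alpha-\beta$. Multiplying $\Gamma$ by positive functions, we obtain $T_{ac}\wedge\chi^{n-1}\geq\mu^{1/n}(\chi^n)^{1-1/n}$ almost everywhere. Letting $\chi$ run through a countable dense set gives $T_{ac}^n\geq\mu$.
\end{proof}

Fix a K\"ahler class $\omega$ on $X$ and a constant $C_0\geq\max(1,\omega^n)$. We call a class \textit{admissible} if it is a difference of two nef classes that are both $\leq C_0\omega$. In this section and the next, $C$ denotes constants depending only on $n$ and $C_0$. In particular, \textit{they do not depend on the model}.

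If $\xi$ is admissible, then
\begin{equation}\label{eq-lip}
\vol(\xi+s\omega)\leq\vol(\xi)+Cs\qquad(0\leq s\leq1).
\end{equation}
Indeed, every nef $Q\leq\xi+s\omega$ satisfies $\vol(\xi)\geq\vol(Q-s\omega)\geq Q^n-Cs$. The next lemma is the orthogonality and differentiability argument of \cite{BDPP13, BFJ09}.

\begin{lemm}\label{lem-diff}
Let $\xi$ be admissible with $V:=\vol(\xi)\geq1/C_0$. There is a linear form $\gamma\mapsto\gamma\cdot\pp{\xi}$ on classes such that the following hold for admissible $\gamma$, nef $Q\leq\xi$, and $|s|\leq1$:
\begin{itemize}
\item[(a)] $|\gamma\cdot Q^{n-1}-\gamma\cdot\pp{\xi}|\leq C(V-Q^n)^{1/2}$;
\item[(b)] $\xi\cdot\pp{\xi}=V$;
\item[(c)] $\vol(\xi+s\gamma)\leq V+ns\,\gamma\cdot\pp{\xi}+Cs^2$.
\end{itemize}
In particular, $\pp{\xi}=\xi^{n-1}$ if $\xi$ is nef.
\end{lemm}

\begin{proof}
Writing $\gamma$ as a difference of nef classes, we deduce from Proposition \ref{prop-morse} that
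\begin{equation}\label{eq-low}
\vol(Q+s\gamma)\geq Q^n+ns\,\gamma\cdot Q^{n-1}-Cs^2.
\end{equation}
The same estimate applies to $\gamma=\xi-Q$. Since $Q+s(\xi-Q)\leq\xi$ for $0\leq s\leq1$, we get
\[
0\leq(\xi-Q)\cdot Q^{n-1}\leq C(V-Q^n)^{1/2}.
\]
Choose nef $Q_l\leq\xi$ such that $Q_l^n\to V$ and $\gamma\cdot Q_l^{n-1}$ has a limit $\ell$. Then $\xi\cdot Q_l^{n-1}\to V$. If $\xi+s\gamma$ is big, Theorem \ref{thm-known} (3) gives
\[
\vol(\xi+s\gamma)\leq (V+s\ell)^n/V^{n-1}\leq V+ns\ell+Cs^2.
\]
For large $C$ the last expression is non-negative, so it bounds the volume in all cases. Comparing with \eqref{eq-low}, we find $ns(\gamma\cdot Q^{n-1}-\ell)\leq V-Q^n+Cs^2$ for all $|s|\leq1$. Thus $\ell$ does not depend on the sequence, and (a), (b), (c) follow.
\end{proof}

\section{Volumes with prescribed singularities along the diagonal}\label{Sec-diag}

In this section, we recover the intersection number with $K_X$ from volumes on $X\times X$. The result is Proposition \ref{prop-diag}.

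Let $Z\to X\times X$ be the blow-up of the diagonal, with exceptional divisor $p\colon E\to X$. Subscripts $1$ and $2$ denote pull-backs from the two factors. After scaling $\omega$, we assume that
\[
\varpi:=\omega_1+\omega_2-E
\]
is K\"ahler, and we use the same letter for its restriction to $E$. The class $H:=-E|_E$ is the tautological class of $\Omega_X$, and $\varpi=2\omega+H$ on $E$. Therefore
\begin{equation}\label{eq-push}
p_*\varpi^{n-1}=1,\qquad p_*\varpi^{n}=K_X+2n\omega=:\kappa.
\end{equation}
We take $C_0$ so large that $K_X$ is admissible, and we set
\[
N:=2n-1,\qquad b:=\binom{N}{n}=\binom{N}{n-1},\qquad c_n:=2^nb.
\]

The first lemma holds in both (K) and (P).

\begin{lemm}\label{lem-lower}
Let $P\leq C_0\omega$ be nef with $P^n\geq1/C_0$, and let $0<s\leq1/C$. There is a decomposition $P-s\omega=Q+D$ on a model $Y'$, with $Q$ K\"ahler and $D$ effective, such that
\begin{equation}\label{eq-Q}
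Q^n> P^n-ns\,\omega\cdot P^{n-1}-s^2.
\end{equation}
For any such $Q$, we have $\omega\cdot Q^{n-1}\geq\omega\cdot P^{n-1}-C\sqrt s$, and on $Y'\times_XE$ we have
\[
(2Q+s\varpi)^N\geq c_ns^{n-1}\Big(P^n+\frac s2K_X\cdot P^{n-1}-Cs^{3/2}\Big).
\]
\end{lemm}

\begin{proof}
The decomposition exists by Proposition \ref{prop-morse} and Theorem \ref{thm-known} (2). Since $P^n-Q^n\leq Cs$, Lemma \ref{lem-diff} (a) gives $|\gamma\cdot(Q^{n-1}-P^{n-1})|\leq C\sqrt s$ for $\gamma=\omega$ and $\gamma=K_X$. All terms in the expansion of $(2Q+s\varpi)^N$ are non-negative. By \eqref{eq-push}, those containing $Q^n$ and $Q^{n-1}$ add up to
\[
c_ns^{n-1}\Big(Q^n+ns\,\omega\cdot Q^{n-1}+\frac s2K_X\cdot Q^{n-1}\Big).
\]
The conclusion follows from \eqref{eq-Q}.
\end{proof}

In the rest of this section we work in (K), and we fix K\"ahler forms representing $\omega$ and $\varpi$. On $E$, write $\varpi=\varpi_v+\varpi_h$, using the tangent spaces of the fibers of $p$ and their $\varpi$-orthogonal complements. We also require that $\varpi_h\leq C_0\,p^*\omega$.

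\begin{lemm}\label{lem-upper}
Let $\alpha$ be an admissible class on $X$ with $V:=\vol(\alpha)\geq1/C_0$. For $0<s\leq1/C$, the volume on $E$ satisfies
\[
\vol(2\alpha+sH)\leq c_ns^{n-1}\Big(V+\frac s2K_X\cdot\pp{\alpha}+Cs^{5/4}\Big).
\]
\end{lemm}

\begin{proof}
Set $e:=s/2$ and $\xi:=\alpha-2e\omega+e\varpi$, so that $2\alpha+sH=2\xi$. We may assume that $\xi$ is big. Let $Q\leq\alpha$ be a K\"ahler class on a model $Y$ with $Q^n\geq V/2$.

\smallskip
\textit{Step 1.} Put $\delta:=\sqrt e$. We construct a K\"ahler form $q\in Q$ such that the set $G:=\{q\geq\delta\omega\}$ satisfies
\begin{equation}\label{eq-equi}
\int_{Y\setminus G}\omega\wedge q^{n-1}\leq C\sqrt\delta.
\end{equation}
Lemma \ref{lem-lower} gives $Q-\delta\omega=Q'+D$ on a model $Y'$ over $Y$, with $\omega\cdot Q'^{\,n-1}\geq\omega\cdot Q^{n-1}-C\sqrt\delta$. Take K\"ahler forms $q_0\in Q$ and $q'\in Q'$, and write
\[
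q'+\delta\omega+[D]=q_0+dd^c\psi.
\]
The function $\psi$ descends to $Y$. Every curve contracted by $Y'\to Y$ has negative intersection with $D$, so it lies in $D$. Hence $\psi$ is smooth on the open set $\{\psi>-\infty\}\subset Y$. Using a regularized maximum, put $q:=q_0+dd^c\max_{\rm reg}(\psi,-M)$. This is a K\"ahler form, and it equals $q'+\delta\omega$ on $\{\psi>1-M\}$. For large $M$, this gives \eqref{eq-equi}.

\smallskip
\textit{Step 2.} On $E_Y:=Y\times_XE$, consider the closed positive form
\[
\Gamma:=\binom{N-1}{n}e^{n-2}q^n\wedge\varpi^{n-2}+\binom{N-1}{n-1}e^{n-1}q^{n-1}\wedge\varpi^{n-1}.
\]
By \eqref{eq-push}, we have
\begin{equation}\label{eq-pair}
\xi\cdot\Gamma=be^{n-1}\Big(Q^n+\frac nN(\alpha-Q-2e\omega+e\kappa)\cdot Q^{n-1}\Big).
\end{equation}
Let $\chi:=q+e\varpi_v$, which is a Hermitian form on $E_Y$. Let $\tau\geq0$ be the trace of $\varpi_h$ with respect to $q$. Expanding $\varpi=\varpi_v+\varpi_h$, we find
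\begin{gather*}
\chi^N=be^{n-1}q^n\wedge\varpi^{n-1},\qquad \tau\chi^N=be^{n-1}q^{n-1}\wedge\varpi^n,\\
\Gamma=(1+e\tau)\binom{N-1}{n}e^{n-2}q^n\wedge\varpi_v^{n-2}+\binom{N-1}{n-1}e^{n-1}q^{n-1}\wedge\varpi_v^{n-1}.
\end{gather*}
Without the factor $1+e\tau$, the last expression is $\chi^{N-1}$. Thus, for a semi-positive $(1,1)$-form $T$, the ratio $T\wedge\Gamma/\chi^N$ is the mean of the diagonal entries of $T$ in an adapted $\chi$-orthonormal frame, with the $n-1$ vertical entries multiplied by $1+e\tau$. The arithmetic-geometric mean inequality and Hadamard's inequality yield
\[
T\wedge\Gamma\geq(T^N)^{1/N}\mu^{1-1/N},\qquad\text{where }\mu:=\sqrt{1+e\tau}\,\chi^N.
\]
By Theorem \ref{thm-known} (4), the class $\xi$ contains a positive current $T$ with $T_{ac}^N=\vol(\xi)\mu/\int\mu$. Since $\xi\cdot\Gamma\geq\int T_{ac}\wedge\Gamma$, we obtain
\begin{equation}\label{eq-dual}
\vol(\xi)\leq(\xi\cdot\Gamma)^N\Big(\int\mu\Big)^{1-N}.
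\end{equation}

\smallskip
\textit{Step 3.} Over $G$ we have $e\tau\leq C\sqrt e$, and hence $\sqrt{1+e\tau}\geq1+\frac12e\tau(1-C\sqrt e)$. Over $Y\setminus G$, the integral of $\tau\chi^N$ is at most $Ce^{n-1}e^{1/4}$, by \eqref{eq-equi} and $\varpi_h\leq C_0\omega$. Therefore
\[
\int\mu\geq be^{n-1}\Big(Q^n+\frac e2\kappa\cdot Q^{n-1}-Ce^{5/4}\Big).
\]
Insert this and \eqref{eq-pair} into \eqref{eq-dual}, and let $Q^n\to V$. Lemma \ref{lem-diff} and a Taylor expansion give
\[
\vol(\xi)\leq be^{n-1}\Big(V+e\big(n(\kappa-2\omega)-(n-1)\kappa\big)\cdot\pp{\alpha}+Ce^{5/4}\Big).
\]
The class in the inner parentheses is $\kappa-2n\omega=K_X$. Multiplying by $2^N$ finishes the proof.
\end{proof}

We integrate these two bounds by means of the following theorem.

\begin{theo}[{\cite{WN24}; see also \cite{Vu23}}]\label{thm-WN}
Let $\xi$ be a class on a compact K\"ahler manifold $Z$ of dimension $d$, and let $E\subset Z$ be a smooth connected hypersurface. Assume that $\xi$ contains a K\"ahler current that is smooth near some point of $E$. Then
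\[
\frac{d}{ds}\Big|_{s=0}\vol(\xi+sE)=d\cdot\vol_{Z|E}(\xi).
\]
\end{theo}

Here $\vol_{Z|E}(\xi)$ is the supremum of $\int_{E\setminus\Sigma}T^{d-1}$ over the positive currents $T\in\xi$ that are smooth outside an analytic set $\Sigma\not\supset E$. By \cite{Dem92} and \cite[Theorem 1.16]{BEGZ10}, one gets the same number from K\"ahler currents with analytic singularities. Clearly $\vol_{Z|E}(\xi)\leq\vol(\xi|_E)$.

\begin{defi}\label{def-v}
For a class $\xi$ on a model $Y$, let $Z_Y$ be the blow-up of the diagonal of $Y\times Y$, with exceptional divisor $F_Y$. For $\e\geq0$, we set
\[
v_\xi(\e):=\vol(\xi_1+\xi_2-\e F_Y).
\]
Equivalently, $v_\xi(\e)$ is the supremum of $\int T_{ac}^{2n}$ over the positive currents $T\in\xi_1+\xi_2$ on $Y\times Y$ whose generic Lelong number along the diagonal is at least $\e$.
\end{defi}

\begin{prop}\label{prop-diag}
For real numbers $V$ and $a$, set
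\[
\Phi_\e(V,a):=\binom{2n}{n}V^2-2nc_n\int_0^\e s^{n-1}\Big(V+\frac s2a\Big)ds.
\]
Let $\alpha$ be as in Lemma \ref{lem-upper} and $P$ be as in Lemma \ref{lem-lower}. Then, for $0\leq\e\leq1/C$,
\begin{align}
v_\alpha(\e)&\geq\Phi_\e\big(\vol(\alpha),\,K_X\cdot\pp{\alpha}\big)-C\e^{n+5/4},\label{eq-va}\\
v_P(\e)&\leq\Phi_\e\big(P^n,\,K_X\cdot P^{n-1}\big)+C\e^{n+5/4}.\label{eq-vP}
\end{align}
\end{prop}

\begin{proof}
Let $\xi$ be $\alpha$ on $Y=X$, or $P$ on its model $Y$. Push $\varpi$ forward to $X\times X$, pull it back to $Z_Y$, and subtract $[F_Y]$. This gives a positive current $\varpi_Y\in\omega_1+\omega_2-F_Y$. It agrees with $\varpi$ on a Zariski open set that meets $F_Y$.

Choose a class $\omega'$ on $Y$ such that $\omega'_1+\omega'_2-F_Y$ contains a K\"ahler form $\varpi'$. Let $0<s\leq1/C$. For small $r>0$, the class $\xi-(s-r)\omega-r\omega'$ is big, so it contains a positive current $T$ that is smooth on a Zariski open set. The current $T_1+T_2+(s-r)\varpi_Y+r\varpi'$ shows that Theorem \ref{thm-WN} applies. Hence
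\[
v_\xi(\e)=v_\xi(0)-2n\int_0^\e\vol_{Z_Y|F_Y}(\xi_1+\xi_2-sF_Y)\,ds.
\]

For $\xi=\alpha$, the integrand is at most $\vol(2\alpha+sH)$, and currents of the form $T_1+T_2$ show that $v_\alpha(0)\geq\binom{2n}n\vol(\alpha)^2$. Lemma \ref{lem-upper} then gives \eqref{eq-va}.

For $\xi=P$, we have $v_P(0)=\binom{2n}n(P^n)^2$. Take $P-s\omega=Q+D$ as in Lemma \ref{lem-lower} and a K\"ahler form $q\in Q$, and let $T$ be the push-forward of $q+[D]$ to $Y$. The current $T_1+T_2+s\varpi_Y$ shows that the integrand is at least $(2Q+s\varpi)^N$. This gives \eqref{eq-vP}.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}

We now compare \eqref{eq-va} on the nearby fibers with \eqref{eq-vP} on the central fiber.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $t_j\to0$, and write $X_j:=X_{t_j}$ and $\alpha_j:=K_{X_j}+\beta_{j}$ for $j\geq 0$, where $t_0=0$. We may pass to subsequences freely. Convergence on the fibers is understood in local product coordinates for $f$.

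By the Kodaira--Spencer stability theorem, there are K\"ahler forms $\omega_j\to\omega_0$ in $C^\infty$. Using harmonic representatives, we find smooth forms $\theta_j\in\alpha_j$ with $\theta_j\to\theta_0$ in $C^\infty$. Blow up the relative diagonal of $\X\times_S\X$ and fix a smooth metric on the line bundle of its exceptional divisor. After scaling all $\omega_j$ by one constant, we obtain K\"ahler forms $\varpi_j\to\varpi_0$ as in Section \ref{Sec-diag}. Thus $C_0$ can be chosen independently of $j$.

In Steps 1--3, we assume that $\beta_0$ is K\"ahler and that $\vol(\alpha_j)\to V>0$. We represent the classes $\beta_j$ by K\"ahler forms converging in $C^\infty$. We may assume that the limits
\[
a:=\lim_j K_{X_j}\cdot\pp{\alpha_j},\qquad a':=\lim_j\beta_j\cdot\pp{\alpha_j}
\]
exist. Lemma \ref{lem-diff} (b) gives
\begin{equation}\label{eq-orth}
a+a'=V.
\end{equation}
Let $\varphi_j$ be the largest $\theta_j$-psh function that is $\leq0$. Since $\sup\varphi_j=0$, we may assume that $\varphi_j\to\varphi$ in $L^1$, where $\varphi$ is $\theta_0$-psh.

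\smallskip
\textit{Step 1: Approximation of $\varphi$.} We carry out Demailly's construction \cite{Dem92} on all the fibers at once. Take finitely many coordinate balls $U'_i\Subset U''_i\Subset U_i$ such that the $U'_i$ cover the fibers near $X_0$. Choose potentials $g_{i,j}$ of $\theta_j$ that converge uniformly on $U_i$. For $k\in\mathbb{Z}_+$, let $B_{i,j}(z,w)$ be the Bergman kernel of $U_i$ with weight $e^{-k(g_{i,j}+\varphi_j)}$, and put
\[
\psi_{i,j}(z):=\frac1k\log B_{i,j}(z,z)-g_{i,j}(z).
\]
There is a constant $C_1$, independent of $j$ and $k$, such that
\begin{equation}\label{eq-berg}
\psi_{i,j}\geq\varphi_j-C_1/k,\qquad \psi_{i,j}\leq\psi_{i',j}+C_1/k\ \text{ on }U''_i\cap U''_{i'}.
\end{equation}
The first inequality is the Ohsawa--Takegoshi theorem for a point. For the second, both kernels at a point $x$ are comparable to the kernel of a ball of fixed radius around $x$. This follows by cutting off and solving $\overline\partial$ with the additional weight $n\log|z-x|^2+|z|^2$. On that ball, $g_{i,j}-g_{i',j}$ is the real part of a holomorphic function, so it does not affect the comparison.

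Choose smooth functions $-2\leq\rho_i\leq0$, equal to $0$ on $U'_i$ and to $-2$ outside a compact subset of $U''_i$. By \eqref{eq-berg}, the function
\[
\psi_j(x):=\max_{i\,:\,x\in U''_i}\big(\psi_{i,j}(x)+C_1\rho_i(x)/k\big)
\]
is $(\theta_j+\delta_k\omega_j)$-psh, where $\delta_k=O(1/k)$ is independent of $j$.

Fix $k$. The kernels $B_{i,j}$ are locally uniformly bounded, so a subsequence converges locally uniformly. On the diagonal, the limit is a locally uniformly convergent sum $\sum_l|h_l|^2$ with $h_l$ holomorphic. By the strong Noetherian property, it is locally comparable to a finite partial sum. Hence $\psi_j$ converges to a $(\theta_0+\delta_k\omega_0)$-psh function
\[
\psi\geq\varphi-C_1/k
\]
that has analytic singularities with bounded remainder. The convergence is locally uniform outside the polar set $\Sigma$ of $\psi$.

On a model $Y$ of $X_0$ resolving these singularities, we have
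\[
\theta_0+\delta_k\omega_0+dd^c\psi=R+[D],
\]
where $D$ is an effective $\Q$-divisor and $R\geq0$ has bounded potentials. The class $P_k$ of $R$ is nef, and $P_k\leq\alpha_0+\delta_k\omega_0$. For $0\leq s\leq1$, we obtain
\begin{align}
(P_k+s\beta_0)^n&=\int_{X_0\setminus\Sigma}(\theta_0+\delta_k\omega_0+s\beta_0+dd^c\psi)^n\notag\\
&\leq\liminf_j\vol(\alpha_j+\delta_k\omega_j+s\beta_j)\label{eq-twist}\\
&\leq V+nsa'+Cs^2+C\delta_k.\notag
\end{align}
The first inequality uses the continuity of Monge--Amp\`ere measures under uniform convergence, and the fact that non-pluripolar masses are bounded by the volume \cite{BEGZ10}. The second uses \eqref{eq-lip} and Lemma \ref{lem-diff} (c).

\smallskip
\textit{Step 2: Specialization on the product.} We claim that
\begin{equation}\label{eq-usc}
\liminf_jv_{\alpha_j}(\e)\leq v_{P_k}(\e)\qquad(0\leq\e\leq1/C).
\end{equation}
Denote the left-hand side by $v$; we may assume $v>0$. Apply Theorem \ref{thm-known} (4) on the blow-up of $X_j\times X_j$, with a volume form proportional to $\varpi_j^{2n}$, and push the resulting current forward. We get positive currents
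\[
T_j=\theta_{j,1}+\theta_{j,2}+dd^c\Psi_j,\qquad\sup\Psi_j=0,
\]
with Lelong number at least $\e$ along the diagonal. A subsequence converges to a current $T=\theta_{0,1}+\theta_{0,2}+dd^c\Psi$ with the same bound on Lelong numbers. Theorem \ref{thm-known} (5), applied off the diagonal, gives $\int T_{ac}^{2n}\geq v$.

The function $u_j(y):=\sup_x\Psi_j(x,y)$ is $\theta_j$-psh and $\leq0$, so $u_j\leq\varphi_j$. Similarly, $\Psi_j(\cdot,y)\leq u_j(y)+\varphi_j$. Thus $\Psi_j(x,y)\leq\varphi_j(x)+\varphi_j(y)$, and in the limit
\[
\Psi(x,y)\leq\psi(x)+\psi(y)+2C_1/k.
\]
It follows that the current
\[
T+\delta_k(\omega_{0,1}+\omega_{0,2})-[D\times Y]-[Y\times D]
\]
on $Y\times Y$ is positive. It lies in $P_{k,1}+P_{k,2}$, and its generic Lelong number along the diagonal is at least $\e$. This proves \eqref{eq-usc}.

\smallskip
\textit{Step 3: Comparison of coefficients.} Taking $\e=0$ in \eqref{eq-usc} gives $P_k^n\geq V$. Together with \eqref{eq-twist}, this shows that
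\[
\lim_kP_k^n=V,\qquad\limsup_k\beta_0\cdot P_k^{n-1}\leq a'.
\]
In particular, $V\leq\lim_k\vol(\alpha_0+\delta_k\omega_0)=\vol(\alpha_0)$.

By \eqref{eq-usc} and Proposition \ref{prop-diag}, we have
\[
\Phi_\e(V,a)\leq\Phi_\e\big(P_k^n,\,K_{X_0}\cdot P_k^{n-1}\big)+C\e^{n+5/4},
\]
where $C$ is independent of $k$. The coefficient of the second variable in $\Phi_\e$ is a negative constant times $\e^{n+1}$. Letting first $k\to\infty$ and then $\e\to0$, we obtain
\[
\limsup_kK_{X_0}\cdot P_k^{n-1}\leq a.
\]
Theorem \ref{thm-known} (3) and \eqref{eq-orth} now give
\[
\vol(\alpha_0)^{1/n}V^{1-1/n}\leq\limsup_k\,(K_{X_0}+\beta_0)\cdot P_k^{n-1}\leq a+a'=V.
\]
Therefore $\vol(\alpha_0)=V$.

\smallskip
\textit{Step 4: The general case.} By \eqref{eq-lip}, we may assume that $\vol(\alpha_j+s\omega_j)$ converges locally uniformly for $s\geq0$ to a function $W(s)$. Both $W$ and $W_0(s):=\vol(\alpha_0+s\omega_0)$ are continuous, non-negative, and non-decreasing. Set $s_0:=\inf\{s>0\mid W(s)>0\}<\infty$. Steps 1--3 show that $W=W_0$ for $s>s_0$, and hence at $s_0$. If $s_0>0$, both functions vanish on $[0,s_0]$. In either case $W(0)=W_0(0)$.
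\end{proof}

\section{Applications of Theorem \ref{thm-main}}

In this section, we deduce Theorems \ref{thm-const} and \ref{thm-approx}. We write $\alpha_t:=K_{X_t}+\beta_t$.

\begin{proof}[Proof of Theorem \ref{thm-const}]
The function $t\mapsto\vol(\alpha_t)$ is continuous by Theorem \ref{thm-main}. We may replace $S$ by a relatively compact ball. By Fujiki \cite{Fuj79, Fuj82}, the reduced relative Douady space of $f$ has countably many irreducible components, and each is proper over $S$.

Apply resolution of singularities, generic smoothness, and induction on dimension. We obtain a cover of this space by countably many connected manifolds $W^\circ$, each Zariski open in an irreducible analytic subset $W$, over which the universal ideal has a simultaneous projective log resolution. Let $D_w$ be the divisor of this ideal on the fiber over $w$. Let $F_w$ be a family of effective exceptional divisors with $-F_w$ relatively ample.

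Suppose that $\vol(\alpha_t)>c>0$. By \cite{Bou02}, the class $\alpha_t$ contains a K\"ahler current with analytic singularities and absolutely continuous mass greater than $c$. Its ideal defines a point $w$ of some $W^\circ$. For suitable $\lambda>0$ and small $r>0$, the class $\alpha_t-\lambda D_w-rF_w$ is K\"ahler, with self-intersection greater than $c$.

These classes form a flat section of type $(1,1)$ over $W^\circ$, which is K\"ahler near $w$. By \cite[Theorem 0.9]{DP04}, such a section is K\"ahler at very general points. By continuity, the volume is therefore at least $c$ on the whole image of $W$, which is an analytic subset of $S$.

Thus the open set $\{\vol(\alpha_t)>c\}$ is covered by countably many analytic subsets on which the volume is at least $c$. If this open set is non-empty, one of those subsets equals $S$ by Baire's theorem. Hence the volume is constant.
\end{proof}

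For Theorem \ref{thm-approx}, we recall two facts. Let $\theta$ be a smooth form in a big class, and let $\varphi_\theta$ be the largest $\theta$-psh function that is $\leq0$. Write $\mathrm{MA}$ for the non-pluripolar Monge--Amp\`ere measure.
\begin{itemize}
\item If $\varphi\leq0$ is $\theta$-psh, then $\mathrm{MA}(\varphi)=\theta^n$ on $\{\varphi=0\}$. Moreover, the volume of the class is $\int_{\{\varphi_\theta=0\}}\theta^n$ (see \cite{DT21}).
\item If the mass of $\mathrm{MA}(\varphi)$ equals the volume, and a $\theta$-psh function $u$ satisfies $u\leq\varphi$ almost everywhere for $\mathrm{MA}(\varphi)$, then $u\leq\varphi$ (see \cite{DDL18}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
Choose smooth forms $\theta_t\in\alpha_t$ converging to $\theta_0$ in $C^\infty$. Let $\varphi$ be a limit, in $L^1$ and almost everywhere, of $\varphi_{\theta_t}$ along a sequence $t\to0$. Theorem \ref{thm-main} and Fatou's lemma give
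\[
\vol(\alpha_0)=\lim_t\int_{\{\varphi_{\theta_t}=0\}}\theta_t^n\leq\int_{\{\varphi=0\}}\theta_0^n.
\]
So $\mathrm{MA}(\varphi)$ has full mass and is carried by $\{\varphi=0\}$. The second fact shows that $\varphi=\varphi_{\theta_0}$. Hence $\varphi_{\theta_t}\to\varphi_{\theta_0}$ in $L^1$.

Now let $u$ be any $\theta_0$-psh function. Take smooth functions $g_l$ on $\X$ that decrease to $u$ on $X_0$, and set $u_{l,t}:=g_l+\varphi_{\theta_t+dd^cg_l}$. These functions are $\theta_t$-psh, and $u_{l,t}\to u_{l,0}$ by the previous paragraph. Since $u\leq u_{l,0}\leq g_l$, a diagonal argument finishes the proof.
\end{proof}

\begin{cor}\label{cor-kahler}
Let $f\colon\X\to S$ be a family, and let $\omega$ be a K\"ahler form on $\X$.

{\rm (1)} The function $\e\mapsto\vol(K_{X_t}+\e\omega)$ on $[0,\infty)$ is independent of $t$. In particular, so are the pseudo-effectivity of $K_{X_t}$ and its numerical dimension defined by the growth of this function.

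{\rm (2)} If a vector bundle $\mathcal{E}$ on $\X$ is nef on every fiber, then the volume of the tautological class of $K_{X_t}\otimes\mathcal{E}\otimes\det\mathcal{E}$ is independent of $t$.
\end{cor}

\begin{proof}
Part (1) is Theorem \ref{thm-const} with $\beta=\e\omega$. For (2), apply that theorem locally on $S$ to $\mathbb{P}(\mathcal{E})\to S$, with $\beta$ representing $\mathcal{O}(\operatorname{rank}\mathcal{E}+1)$.
\end{proof}

\section{On direct image sheaves in arbitrary characteristic}

In this section, we prove Theorem \ref{thm-charp}. Sections of direct image sheaves replace currents, and a count of jets replaces Theorem \ref{thm-WN}. We take the geometric fibers over uncountable algebraically closed fields.

Let $U$ be a finite-dimensional space of sections of a line bundle on a variety. We denote by $r_j(U)$ the codimension in $U\otimes U$ of the sections that vanish to order at least $j$ at the generic point of the diagonal. For $U'\subset U$, we have
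\begin{equation}\label{eq-r}
0\leq r_j(U)-r_j(U')\leq(\dim U)^2-(\dim U')^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-charp}]
The last assertion follows from the inequality and the upper semi-continuity of $h^0$. To prove the inequality, we may assume by continuity that $A$ is an ample $\Q$-divisor. We may also assume that $L:=K_{X_\eta}+A$ is big. Otherwise, we apply the big case to $sA$, with $s>1$ rational and decreasing to the threshold at which $K_{X_\eta}+sA$ ceases to be big.

Set $V:=\vol(L)$. Below, $m$ tends to infinity through factorials, so it is as divisible as needed.

\smallskip
\textit{Step 1: The specialized linear series.} Let $X_F$ be the generic fiber over the fraction field. Choose a very ample line bundle $M$ on $\X$, an integer $l$ with $lL$ Cartier, and an injection $lL\hookrightarrow lM$ on $X_F$. For $l\mid m$, set
\[
\Lambda_m:=H^0(X_F,mL)\cap H^0(\X,mM).
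\]
This is a saturated submodule. Its reduction $U_m\subset H^0(X_0,mM)\subset H^0(Y,mM)$ therefore has dimension $h^0(X_\eta,mL)$. The $U_m$ form a graded linear series. For every large multiple $m$ of $l$, a non-zero section of $mL-M$ can be scaled to have non-zero reduction, so $U_m$ defines a birational map.

Fix a large multiple $k$ of $l$. Let $kP_k$ be the moving part of $U_k$ on the normalized blow-up $Y_k\to Y$ of its base ideal. Then $P_k$ is nef and $P_k\leq M$. The space $(U_k)^{m/k}$ is contained in both $U_m$ and $H^0(Y_k,mP_k)$, and it has dimension $P_k^nm^n/n!+o(m^n)$. Fujita's approximation for birational graded linear series \cite[Theorem 3.5]{LM09} says that $P_k^n\to V$.

For rational $s>0$, the product of $(U_k)^{m/k}$ with the reduction of $H^0(\X,msA)$ lies in the reduction of $H^0(X_F,m(L+sA))$. It contains the powers of a free birational system of a multiple of $P_k+sA$. Hence $(P_k+sA)^n\leq\vol(L+sA)$. Letting $k\to\infty$ and then $s\to0$, we deduce from Lemma \ref{lem-diff} (c) that
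\begin{equation}\label{eq-A}
\limsup_kA\cdot P_k^{n-1}\leq A\cdot\pp{L}.
\end{equation}

The scheme $\X$ is smooth over the base near the generic point of the special fiber. There the thickenings of the relative diagonal are flat over the base. The kernel of the jet map on $\Lambda_m\otimes\Lambda_m$ is thus saturated, and it reduces into the kernel on $X_0$. So $r_j(U_m)\leq r_j(H^0(X_\eta,mL))$. By \eqref{eq-r}, we obtain
\begin{equation}\label{eq-spec}
r_j\big(H^0(Y_k,mP_k)\big)\leq r_j\big(H^0(X_\eta,mL)\big)+o(m^{2n}).
\end{equation}
We apply this with $j=\lfloor\e m\rfloor$ for small $\e>0$.

\smallskip
\textit{Step 2: An upper bound on the generic fiber.} On a model $X'$ of $X_\eta$, the pull-back of $\Omega_{X_\eta}$ has a filtration with line bundle quotients $L_1,\dots,L_n$, whose sum is $K_{X_\eta}$. Hence
\[
r_j\big(H^0(X_\eta,mL)\big)\leq\sum_{i<j}h^0(X_\eta,S^i\Omega\otimes2mL)
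\leq\sum_{u\in\mathbb{Z}_{\geq0}^n,\ |u|<j}h^0\Big(X',2mL+\sum_\nu u_\nu L_\nu\Big).
\]
The terms of the last sum are uniformly $O(m^n)$. If $u/m\to x$, then the upper limit of the corresponding term divided by $m^n/n!$ is at most $\vol(2L+\sum x_\nu L_\nu)$. This is seen by adding an arbitrarily small ample divisor. By Lemma \ref{lem-diff} (c), this volume is at most
\[
2^n\Big(V+\frac n2\sum_\nu x_\nu L_\nu\cdot\pp{L}+C|x|^2\Big).
\]
We integrate over the simplex $\{x\geq0,\ \sum x_\nu\leq\e\}$. On the slice $\sum x_\nu=s$, the mean of each $x_\nu$ is $s/n$. Fatou's lemma gives
\begin{equation}\label{eq-gen}
\limsup_m\frac{r_j(H^0(X_\eta,mL))}{m^{2n}}\leq\frac{c_n}{N!}\int_0^\e s^{n-1}\Big(V+\frac s2K_{X_\eta}\cdot\pp{L}+Cs^2\Big)ds.
\end{equation}

\smallskip
\textit{Step 3: A lower bound on the special fiber.} We use the notation of Section \ref{Sec-diag} for the fixed variety $Y$. Choose $\omega$ very ample and so positive that $\mathcal{I}_\Delta\otimes(\omega\boxtimes\omega)$ is generated by its space $G$ of global sections.

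Fix $0<s<\e$. By Proposition \ref{prop-morse} and Fujita's approximation, we can take $Q$ in Lemma \ref{lem-lower}, for $P=P_k$, to be an ample $\Q$-divisor on a model $Y'$ over $Y_k$. We can further arrange that $P_k-s'\omega-Q$ is $\Q$-linearly equivalent to an effective divisor for some rational $s'>s$.

Let $i:=\lfloor sm\rfloor$. Multiplying both factors by a non-zero section of $mP_k-i\omega-mQ$, we obtain a map
\[
H^0(Y',mQ)^{\otimes2}\otimes S^iG\longrightarrow H^0(Y_k,mP_k)^{\otimes2}.
\]
Its image vanishes to order at least $i$ along the diagonal. Up to a fixed non-zero factor, the terms of order $i$ form the image of
\[
H^0(Y',mQ)^{\otimes2}\otimes S^iG\longrightarrow H^0(Y'\times_YE,\ 2mQ+i\varpi).
\]
Since $G$ generates $\Omega_Y\otimes\omega^{2}$, the variety $Y'\times_YE$ is closed in $Y'\times\mathbb{P}(G)$. By Fujita's vanishing theorem, which holds in every characteristic, the last map is surjective for large $m$. Its target has dimension $(2Q+s\varpi)^Nm^N/N!+o(m^N)$.

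Now $r_j$ is the sum, over $i<j$, of the dimensions of the spaces of terms of order $i$. Fatou's lemma and Lemma \ref{lem-lower} therefore give
\begin{equation}\label{eq-sp}
\liminf_m\frac{r_j(H^0(Y_k,mP_k))}{m^{2n}}\geq\frac{c_n}{N!}\int_0^\e s^{n-1}\Big(P_k^n+\frac s2K_Y\cdot P_k^{n-1}-Cs^{3/2}\Big)ds.
\end{equation}
The constant $C$ and the permitted range of $\e$ are independent of $k$.

\smallskip
\textit{Step 4: Conclusion.} Combine \eqref{eq-spec}, \eqref{eq-gen}, and \eqref{eq-sp}. Letting first $k\to\infty$ and then $\e\to0$, we get
\[
\limsup_kK_Y\cdot P_k^{n-1}\leq K_{X_\eta}\cdot\pp{L}.
\]
Adding \eqref{eq-A} and using Lemma \ref{lem-diff} (b), we find $\limsup_k(K_Y+A)\cdot P_k^{n-1}\leq V$. Since $P_k^n\to V$, Theorem \ref{thm-known} (3) shows that $\vol(K_Y+A)\leq V$.
\end{proof}

\begin{cor}\label{cor-charp}
Let $f\colon\X\to S$ be a smooth projective morphism with geometrically connected fibers of dimension $n$, where $S$ is a connected Noetherian scheme. Let $L$ be a line bundle that is nef on every fiber.

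{\rm (1)} The volume $\vol(K_{X_t}+L)$ is independent of $t\in S$.

{\rm (2)} If $K_{X_t}$ is big $($resp.\,pseudo-effective$)$ for one $t$, then it is so for all $t$.

{\rm (3)} If $S$ is the spectrum of a discrete valuation ring with closed point $0$, then the cokernel of
\[
f_*\mathcal{O}_\X\big(m(K_{\X/S}+L)\big)\otimes k(0)\longrightarrow H^0\big(X_0,m(K_{X_0}+L)\big)
\]
has dimension $o(m^n)$.
\end{cor}

\begin{proof}
Any two points of $S$ are joined by a chain of specializations and generizations, and each specialization is dominated by a discrete valuation ring. So (1) follows from Theorem \ref{thm-charp}. For (2), apply the same argument with $A=0$, and with $A$ an arbitrarily small positive multiple of a relatively ample divisor. The dimension in (3) is the difference between the values of $h^0$ on the two fibers, so (3) follows from (1).
\end{proof}

\begin{thebibliography}{BDPP13}

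\bibitem[Bou02]{Bou02} S.~Boucksom, \textit{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002).

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, \textit{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[BEGZ10]{BEGZ10} S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \textit{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010).

\bibitem[BFJ09]{BFJ09} S.~Boucksom, C.~Favre, M.~Jonsson, \textit{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[Bri20]{Bri20} I.~Brivio, \textit{Invariance of plurigenera fails in positive and mixed characteristic}, preprint (2020).

\bibitem[CP20]{CP20} J.~Cao, M.~P\u{a}un, \textit{On extension of pluricanonical forms defined on the central fiber of a K\"ahler family}, preprint (2020).

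\bibitem[Chi16]{Chi16} I.~Chiose, \textit{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. \textbf{26} (2016).

\bibitem[Cut15]{Cut15} S.~D.~Cutkosky, \textit{Teissier's problem on inequalities of nef divisors}, J. Algebra Appl. \textbf{14} (2015).

\bibitem[DDL18]{DDL18} T.~Darvas, E.~Di Nezza, C.~H.~Lu, \textit{On the singularity type of full mass currents in big cohomology classes}, Compos. Math. \textbf{154} (2018).

\bibitem[Dem92]{Dem92} J.-P.~Demailly, \textit{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[DP04]{DP04} J.-P.~Demailly, M.~P\u{a}un, \textit{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004).

\bibitem[DT21]{DT21} E.~Di Nezza, S.~Trapani, \textit{Monge--Amp\`ere measures on contact sets}, Math. Res. Lett. \textbf{28} (2021).

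\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle, R.~Lazarsfeld, \textit{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[FLZZ26]{FLZZ26} J.~Fu, X.~Li, D.~Zhang, Z.~Zhang, \textit{Nakai--Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds}, arXiv:2609.40238.

\bibitem[Fuj79]{Fuj79} A.~Fujiki, \textit{Countability of the Douady space of a complex space}, Japan. J. Math. \textbf{5} (1979).

\bibitem[Fuj82]{Fuj82} A.~Fujiki, \textit{On the Douady space of a compact complex space in the category $\mathcal{C}$}, Nagoya Math. J. \textbf{85} (1982).

\bibitem[HLR26]{HLR26} C.~Hacon, Y.~Li, S.~Rao, \textit{On pseudo-effectivity and volumes of adjoint classes in K\"ahler families with projective central fiber}, preprint (2026).

\bibitem[IM24]{IM24} T.~Inayama, S.~Matsumura, \textit{Nakano positivity of singular Hermitian metrics: Approximations and applications}, arXiv:2402.06883.

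\bibitem[IMW24]{IMW24} T.~Inayama, S.~Matsumura, Y.~Watanabe, \textit{Singular Nakano positivity of direct image sheaves of adjoint bundles}, arXiv:2407.11412.

\bibitem[KU85]{KU85} T.~Katsura, K.~Ueno, \textit{On elliptic surfaces in characteristic $p$}, Math. Ann. \textbf{272} (1985).

\bibitem[Kol21]{Kol21} J.~Koll\'ar, \textit{Deformations of varieties of general type}, Milan J. Math. \textbf{89} (2021).

\bibitem[Kol23]{Kol23} J.~Koll\'ar, \textit{Families of stable $3$-folds in positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023).

\bibitem[Lam99]{Lam99} A.~Lamari, \textit{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \textit{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LM09]{LM09} R.~Lazarsfeld, M.~Musta\c{t}\u{a}, \textit{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

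\bibitem[Lev83]{Lev83} M.~Levine, \textit{Pluri-canonical divisors on K\"ahler manifolds}, Invent. Math. \textbf{74} (1983).

\bibitem[Nak04]{Nak04} N.~Nakayama, \textit{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, 2004.

\bibitem[Pau07]{Pau07} M.~P\u{a}un, \textit{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

\bibitem[Pop16]{Pop16} D.~Popovici, \textit{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. \textbf{364} (2016).

\bibitem[Siu98]{Siu98} Y.-T.~Siu, \textit{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

\bibitem[Siu02]{Siu02} Y.-T.~Siu, \textit{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

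\bibitem[Suh08]{Suh08} J.~Suh, \textit{Plurigenera of general type surfaces in mixed characteristic}, Compos. Math. \textbf{144} (2008).

\bibitem[Tak07]{Tak07} S.~Takagi, \textit{Fujita's approximation theorem in positive characteristics}, J. Math. Kyoto Univ. \textbf{47} (2007).

\bibitem[Taka07]{Taka07} S.~Takayama, \textit{On the invariance and lower semi-continuity of plurigenera of algebraic varieties}, J. Algebraic Geom. \textbf{16} (2007).

\bibitem[Vu23]{Vu23} D.-V.~Vu, \textit{Derivative of volumes of big cohomology classes}, preprint (2023).

\bibitem[WN19]{WN19} D.~Witt Nystr\"om, \textit{Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S.~Boucksom, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[WN24]{WN24} D.~Witt Nystr\"om, \textit{Deformations of K\"ahler manifolds to normal bundles and restricted volumes of big classes}, J. Differential Geom. \textbf{128} (2024).

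\end{thebibliography}

\end{document}
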